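# Geodesic flows of $C^2$ metrics of negative curvature are ergodic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the geodesic flow of a complete $C^2$ Riemannian metric with finite volume and bounded negative curvature is Bernoulli. No modulus of continuity of the curvature is assumed. On a closed manifold this flow is merely a $C^1$ Anosov flow, yet the Liouville measure is the only measure satisfying the entropy formula, and it attracts almost every point of every unstable leaf.

## 1. Introduction

Let $M$ be a connected Riemannian manifold of dimension $n\ge2$ and of finite volume. Its geodesic flow $g^t$ acts on the unit tangent bundle $SM$ and preserves the Liouville measure $m$. A vector lies in the *basin* of $m$ if its forward orbit equidistributes to $m$, suitably normalized. If $M$ is closed and the metric is smooth and negatively curved, then by [Ho], [An], [OW] and [BR]

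- $m$ is ergodic, and even Bernoulli,
- $m$ is the only invariant measure whose entropy equals the sum of its positive Lyapunov exponents,
- the basin of $m$ has full Lebesgue measure in every unstable leaf.

The proofs rest on bounded distortion, which fails for hyperbolic systems of class $C^1$. Such systems can have horseshoes of positive measure [Bow], foliations that are not absolutely continuous [RY], and a recurrent volume with no absolutely continuous invariant measure [Ko]. Bonatti, Minkov, Okunev and Shilin [BMOS] found a transitive $C^1$ Anosov diffeomorphism for which almost every orbit converges to a *semi-thick* horseshoe, that is, one of positive measure in the unstable direction. Positive results below the class $C^{1+\alpha}$ impose a condition of Dini type on the derivative; see [Bou], [DGT] and the references there.

It is natural to ask whether these phenomena can occur for geodesic flows. The question arises in two situations.

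First, a $C^2$ metric has continuous curvature, but its geodesic flow is only $C^1$. Second, even for a $C^\infty$ metric on a noncompact manifold, bounds on the curvature control only the first derivative of the flow. For this reason the ergodicity theorems in finite volume, from Hopf's [Ho] to [PPS, Chapter 7], also bound derivatives of the curvature. Without such a bound the horospherical foliations need not be Hölder [BBB].

We show that in both situations the classical conclusion holds. Call a vector *regular* if its geodesic carries no nonzero perpendicular parallel Jacobi field. The regular vectors form an open invariant set $\mathrm{Reg}\subset SM$.

**Theorem 1.** *Let $M$ have a complete $C^2$ metric with finite volume and bounded nonpositive sectional curvature.*

- *If the curvature is negative, then the geodesic flow is Bernoulli with respect to $m$. In particular, it is ergodic and mixing.*
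- *In general, the same holds for the restriction of the flow to $\mathrm{Reg}$, if this set is nonempty.*

For smooth metrics on closed manifolds the second statement is due to Pesin [Pe], Ballmann and Brin [BB], and Burns [Bu]. To our knowledge the first statement is new even for closed $C^2$ surfaces, and even for $C^\infty$ surfaces of finite area and pinched negative curvature. We do not address the measure of $SM\setminus\mathrm{Reg}$.

In class $C^1$, ergodicity says nothing about an individual unstable leaf, so it does not by itself exclude semi-thick horseshoes. Our second theorem does. Denote by $\psi(v)$ the trace of the shape operator of the unstable horosphere of $v$. Its integral is the sum of the positive Lyapunov exponents.

**Theorem 2.** *Let $M$ be closed, with a $C^2$ metric of negative curvature. Then*

- *the normalized Liouville measure is the only invariant probability measure $\mu$ with $h(\mu)=\int\psi\,d\mu$,*
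- *its basin has full Lebesgue measure in every strong unstable leaf and in every sphere $S_pM$.*

**Corollary 3.** *In the setting of Theorem 2, let $\Lambda\neq SM$ be closed and invariant. Then the vectors attracted to $\Lambda$ form a null set in every strong unstable leaf. In particular, there are no semi-thick horseshoes.*

*Proof.* Every vector in the basin of $m$ has a dense forward orbit. ∎

## 2. Plan of the paper

The proof plays two estimates against each other.

The first is that the derivative of the flow sees the curvature only through integrals along geodesics. Oscillations of the curvature below a scale $r$ cancel in these integrals, except for a set of geodesics whose Liouville measure is at most a power of $r$. This is an elementary form of velocity averaging [GLPS], or of the smoothing property of the X-ray transform.

The Hopf argument, however, uses *spliced* geodesics, which follow one typical geodesic in the past and another in the future. A priori all of these might be exceptional. The second estimate rules this out: since the curvature is continuous, geodesics spliced over a time $T$ have density $e^{o(T)}$ with respect to the Liouville measure. They therefore avoid the exceptional sets at scale $e^{-aT}$. This improves the subexponential bound on the density to convergence.

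In section 3 we introduce the Jacobians involved and state two technical lemmas. In section 4 we state the absolute continuity of the spliced measure and deduce Theorem 1 from it. The absolute continuity is proved in section 5, Theorem 2 in section 6, and the technical lemmas in section 7.

## 3. Jacobians and good vectors

### 3.1. Conventions

Rescale the metric so that the curvature lies in $[-1,0]$. Let $X$ be the universal cover and $\pi:SX\to X$ the projection. We lift functions and sets from $SM$ to $SX$ without changing notation. The geodesic of $v$ is $\gamma_v$, and $v^\pm\in\partial X$ are its endpoints. On $SX$ we have $dm=d\lambda\,dt$, where $\lambda$ is a measure on the space of oriented geodesics.

The Jacobi equation, the comparison theorems and the convexity of distance in $X$ hold for $C^2$ metrics. The exponential maps of $X$ are $C^1$ diffeomorphisms. Parallel transport around a loop differs from the identity by at most a constant times the area of a spanning surface. We denote by $\Pi_{xy}$ the parallel transport along the segment from $y$ to $x$.

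In a parallel frame perpendicular to a geodesic, the Jacobi equation reads $Y''+R(t)Y=0$, with $R(t)$ symmetric and $-1\le R(t)\le0$. The associated Riccati equation for $U=Y'Y^{-1}$ is
$$U'+U^2+R=0. \tag{1}$$
We consider only symmetric solutions.

A solution that is nonnegative on $(0,t]$ lies between the solutions $U_0$ and $U_\infty$ with initial values $0$ and $+\infty$. So it is at most $1+1/t$. The difference $V=U_\infty-U_0\ge0$ satisfies $V'=-V^2-U_0V-VU_0$, hence $V\le1/t$.

It follows that, as their radius tends to infinity, the spheres with outer normal $v$ have mean curvature converging uniformly to a bounded continuous function $\psi(v)$. Moreover, every such solution along $\gamma_v$ satisfies $|\operatorname{tr}U(t)-\psi(g^tv)|\le C/t$.

### 3.2. Fronts

Define $J(x,y)$ by the formula $dy=J(x,y)\,dv\,dt$ in polar coordinates at $x$. It is symmetric in $x$ and $y$. For $d=d(x,y)\le1$ it equals $d^{n-1}(1+O(d^2))$.

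A *front* is an open subset $\Sigma$ of a sphere $S_pX$. In the setting of Theorem 2 we also allow bounded open subsets of strong unstable leaves. A front carries the Lebesgue measure $dv$ of the sphere or of the horosphere.

The map $v\mapsto\gamma_v(T)$ embeds $\Sigma$ in the boundary of a convex set, which is orthogonal to the geodesics. Denote its Jacobian by $J_\Sigma(v,T)$. Then $\partial_T\log J_\Sigma=\operatorname{tr}U$ for a nonnegative solution of (1). Therefore
$$\log J_\Sigma(v,T)=\int_0^T\psi(g^tv)\,dt+O(\log T),\qquad T\ge2. \tag{2}$$

### 3.3. The two technical lemmas

For a bounded tensor field $k$ put
$$D[k](v)=\max_{I\subset[-2,2]}\Big|\int_I\Pi_{\gamma_v(0)\gamma_v(t)}\,k(\gamma_v(t))\,dt\Big|,$$
where $I$ runs over intervals. Lipschitz constants of tensor fields are defined using $\Pi$. Let $\mathcal R$ be the curvature tensor.

**Lemma 4.** *For small $r>0$ there are uniformly bounded, $C/r$-Lipschitz tensor fields $\mathcal R_r$ on $M$, converging locally uniformly to $\mathcal R$ as $r\to0$, such that $D_r:=D[\mathcal R-\mathcal R_r]$ satisfies*
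$$\int_{SM}D_r\,dm\le Cr^{1/4}.$$

**Lemma 5.** *Let $T\ge1$, and let $\gamma_1,\gamma_2:[0,T]\to X$ be geodesics with $d(\gamma_1(t),\gamma_2(t))\le r^2$ for all $t$. Put*
$$\theta=T^2r+\int_0^T\big(D_r(\dot\gamma_1)+D_r(\dot\gamma_2)\big)\,dt.$$

*(a) If $\theta\le1$, then $|\log J(\gamma_1(0),\gamma_1(T))-\log J(\gamma_2(0),\gamma_2(T))|\le CT^2\sqrt\theta$.*

*(b) If $U_i$ solves (1) along $\gamma_i$, $0\le U_i\le2$, and $Y$ is an invertible solution of $Y'=U_1Y$, then*
$$|\operatorname{tr}U_1(t)-\operatorname{tr}U_2(t)|\le CT\theta+C\|Y(0)Y(t)^{-1}\|.$$

### 3.4. Good vectors

Fix a compact set $\mathcal K\subset\mathrm{Reg}\subset SM$ with $\mathcal K=-\mathcal K$. In the setting of Theorem 2 we take $\mathcal K=SM$.

**Lemma 6.** *There are $\tau>0$ and a neighborhood of $\mathcal K$ with the following property. If $w$ is in this neighborhood and $Y$ is a perpendicular Jacobi field along $\gamma_w$ whose norm is monotone on $[-\tau,\tau]$, then this norm changes by a factor at least $2$ on that interval.*

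*Proof.* Otherwise normalize $|Y(0)|=1$ and pass to a limit as $\tau\to\infty$ and $w\to\mathcal K$. We obtain a nonzero bounded perpendicular Jacobi field along a regular geodesic. The function $|Y|^2$ is convex and bounded, hence constant. Since $(|Y|^2)''\ge2|Y'|^2$, the field is parallel, a contradiction. ∎

**Definition.** A vector $v\in\mathcal K$ is *good* if

1. the frequency with which its forward orbit visits $\mathcal K$ exists and is positive;
2. for every $\varepsilon>0$ its forward orbit lies outside some compact subset of $SM$ with upper frequency less than $\varepsilon$;
3. for every rational $a>0$, the integral $\int_0^{2T}D_{e^{-aT}}(g^tv)\,dt$ decays exponentially as the integer $T$ tends to infinity.

Almost every vector of $\mathcal K$ is good. Properties 1 and 2 follow from the Birkhoff theorem. The integral in property 3 has $m$-integral at most $CTe^{-aT/4}$, by Lemma 4 and the invariance of $m$. So property 3 follows from the Borel–Cantelli lemma.

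**Lemma 7.** *There is $\delta>0$, depending on $\mathcal K$, with the following property. Let $v$ be good, $d(z,\pi v)\le\delta$ and $T\ge2$. Let $\sigma$ be the geodesic from $z$ to $\gamma_v(T)$, parametrized so that $\sigma(T)=\gamma_v(T)$. Then*
$$d(\dot\sigma(t),g^tv)\le C_ve^{-c_vt},\qquad0\le t\le T,$$
*where $C_v,c_v>0$ depend only on $v$.*

Letting $T\to\infty$, we get the same estimate for the geodesic from $z$ to $v^+$, synchronized with $\gamma_v$ by the Busemann function.

*Proof.* Consider the geodesics that join the points of the segment $[\pi v,z]$ to $\gamma_v(T)$, all arriving at time $T$. Their variation fields are perpendicular Jacobi fields that vanish at time $T$, so their norms are nonincreasing. The points at time $0$ form a curve of length $O(\delta)$. Hence all these geodesics remain $O(\delta)$-close to $\gamma_v$, and so do their velocities.

For small $\delta$, Lemma 6 halves the variation fields in each window of length $2\tau$ centered at a visit of $g^tv$ to $\mathcal K$. By property 1, the number of disjoint such windows in $[0,t]$ grows linearly in $t$. ∎

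## 4. The Hopf argument

Let $u\in SX$ be regular, and choose $\mathcal K$ to be a neighborhood of its image in $SM$. Let $\mathcal W$ be the set of geodesics having a tangent vector in $\mathcal K$ whose base point is within $\delta/2$ of $\pi u$.

We use the following fact [Bal, Lemma III.3.1]. If $\gamma_u$ bounds no flat strip, then any two points of $X\cup\partial X$ close enough to $u^-$ and $u^+$ are joined by a geodesic, and every such geodesic passes as close as we wish to $\pi u$.

It gives an open neighborhood $\mathcal O\subset\mathcal K$ of $u$, with base points within $\delta/2$ of $\pi u$, with the following properties. For $v\in\mathcal O$, $v'\in-\mathcal O$ and $T\ge T_0$, the geodesic $\sigma_T(v,v')$ from $\gamma_{v'}(T)$ to $\gamma_v(T)$ belongs to $\mathcal W$. As $T\to\infty$ it converges to the geodesic $\sigma(v,v')$ from $v'^+$ to $v^+$. The latter is regular, hence unique, and depends continuously on $(v,v')$.

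**Proposition 8.** *Let $\Sigma\subset\mathcal O$ and $\Sigma'\subset-\mathcal O$ be fronts in which almost every vector is good. Then the image of $dv\,dv'$ under $\sigma$ is absolutely continuous with respect to $\lambda$.*

We postpone the proof to section 5.

*Proof of Theorem 1.* We work with the time-one map on $\mathrm{Reg}$. Let $P$ be a finite partition of $SM$ with compact piecewise smooth boundary $\partial P$. The $\varepsilon$-neighborhood of $\partial P$ has measure $O(\varepsilon)$. So almost every $v$ satisfies
$$d(g^kv,\partial P)\ge k^{-2}\quad\text{for all large }|k|. \tag{3}$$

**Step 1: the tail of $P$ is trivial.** We use cross-ratios in the manner of Babillot [Bab].

The future and past tail $\sigma$-algebras of a finite-state stationary process coincide mod $0$ [RS]. Let $F$ be a bounded function measurable with respect to them. By Lemma 7 and (3), on a set of full measure, two vectors on geodesics of $\mathcal W$ that lie on the same stable horosphere have eventually equal future $P$-names. The same holds for unstable horospheres and past names. Hence, for almost every vector $w$ on a geodesic of $\mathcal W$,
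$$F(w)=F^+\big(w^+,\beta_{w^+}(\pi w)\big)=F^-\big(w^-,\beta_{w^-}(\pi w)\big),$$
where $\beta_\xi$ is the Busemann function of $\xi$ and $F^\pm$ are measurable.

By Fubini's theorem, Proposition 8 applies to $\Sigma=\mathcal O\cap S_pX$ and $\Sigma'=-\Sigma$ for almost every $p\in\pi\mathcal O$. Fix such a $p$. Normalize the Busemann functions to vanish at $p$, which only translates the functions $F^\pm(\xi,\cdot)$.

Along $\sigma(v,v')$ the sum $\beta_{v^+}+\beta_{v'^+}$ equals a constant $-G(v,v')$. The function $G$ is continuous and nonnegative. It vanishes exactly when the geodesic passes through $p$, that is, when $v'=-v$. By Proposition 8, for almost all $(v,v',t)$,
$$F^+(v^+,t)=F^-\big(v'^+,-t-G(v,v')\big). \tag{4}$$

Apply (4) four times. For almost every $(v_1,v_2,v_1',v_2')$, the number
$$G(v_1,v_2')+G(v_2,v_1')-G(v_1,v_1')-G(v_2,v_2')$$
is a period of $F^+(v_1^+,\cdot)\in L^\infty(\mathbb R)$. The periods form a closed group and $G$ is continuous. So, for almost every $v_1$, this holds for all $v_2,v_1',v_2'$.

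Take $v_i'=-v_i$, and take $v_2\neq v_1$ close to $v_1$. We get arbitrarily small positive periods, so $F^+(v_1^+,\cdot)$ is constant. By (4), the constant is the same for almost all $v_1\in\Sigma$.

Thus $F$ is flow invariant on the orbits through $\mathcal O$, and $F(v)=c(\pi v)$ almost everywhere on $\mathcal O$ for some function $c$. Then $c(p)=c(q)$ for almost every pair of points joined by a geodesic whose tangent vectors at $p$ and $q$ lie in $\mathcal O$. Fixing a typical $q\ne\pi u$ near $\gamma_u$, we see that $c$ is almost everywhere constant near $\pi u$.

So $F$ coincides almost everywhere with a locally constant invariant function on $\mathrm{Reg}$. In negative curvature $\mathrm{Reg}=SM$ is connected, and $F$ is constant. In general we use the theorem that the geodesic flow is topologically transitive if some geodesic bounds no flat half-plane and every vector is nonwandering [Bal, Theorem III.3.4]. Again $F$ is constant.

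Such partitions generate the Borel $\sigma$-algebra, so the flow is mixing on $\mathrm{Reg}$, and in particular ergodic.

**Step 2: product structure.** Let $\nu$ be a finite measure on $\partial X$ equivalent to the sum of the deck translates of the visual measure from a point $p$ as above. By Proposition 8, $\lambda\ll\nu\times\nu$ on some set of regular geodesics of positive measure. By ergodicity, the deck translates of this set cover almost all regular geodesics.

The map $w\mapsto(w^-,w^+,\beta_{w^-}(\pi w))$ is a homeomorphism of $\mathrm{Reg}\subset SX$ onto an open subset of $\partial X\times\partial X\times\mathbb R$. In these coordinates $m\ll\nu\times\nu\times dt$.

**Step 3: $P$ is very weak Bernoulli.** This is the argument of Ornstein and Weiss [OW]. Below, "small" means tending to zero with $\varepsilon$.

By the martingale theorem, we can cover $\mathrm{Reg}\subset SM$, up to measure $\varepsilon$, by finitely many disjoint product boxes $A^-\times A^+\times I$ of diameter less than $\varepsilon$. We can require that on each box the normalized measure $m$ is $\varepsilon$-close in total variation to the product measure. We also take the boxes small enough for Lemma 7 to apply in them. The *plaques* $\{\xi\}\times A^+\times\{t\}$ lie in unstable horospheres.

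By Lemma 7 and (3), outside a set whose measure tends to zero as $N\to\infty$, a vector has the same $P$-name at all times $\le-N$ as every vector of its plaque. Together with Step 1, this gives an $N$ with the following property. For each $N'\ge N$, all atoms $A$ of $\bigvee_{k=N}^{N'}g^kP$, except a family of small total measure, satisfy:

- $m(\cdot\mid A)$ gives each box nearly its normalized $m$-measure;
- inside the boxes, $A$ is a union of plaques, up to a small fraction of its measure.

For such an atom, the law of the pair (box, forward endpoint) under $m(\cdot\mid A)$ is close in total variation to its law under $m$. So the two measures can be coupled in such a way that, with probability close to one, the two vectors lie in the same box and have the same forward endpoint.

Two such vectors remain $O(\varepsilon)$-close in the future. Their names can differ at a given time only if the $m$-distributed vector is then $O(\varepsilon)$-close to $\partial P$, which has probability $O(\varepsilon)$. Hence the future names under $m(\cdot\mid A)$ and under $m$ are $\bar d$-close, for all lengths.

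Thus $P$ is very weak Bernoulli. An increasing sequence of such partitions generates, so the time-one map and the flow are Bernoulli by Ornstein's theorems [Or]. ∎

## 5. The spliced measure is absolutely continuous

In this section we prove Proposition 8. The parameter $T$ is a large integer. Put $x_T=\gamma_v(T)$, $y_T=\gamma_{v'}(T)$ and
$$L_T(v,v')=\log J_\Sigma(v,T)+\log J_{\Sigma'}(v',T)-\log J(y_T,x_T).$$

### 5.1. The Jacobian of $\sigma_T$

Write a pair of distinct points as $y=\sigma(s)$, $x=\sigma(t)$ with $s<t$. By the definition of $J$,
$$dy\,dx=J(y,x)\,d\lambda(\sigma)\,ds\,dt.$$
Now let $y$ and $x$ run over hypersurfaces whose normals make angles $\alpha'$ and $\alpha$ with $\sigma$. We obtain
$$d\lambda=\frac{\cos\alpha\cos\alpha'}{J(y,x)}\,dA(y)\,dA(x).$$

We apply this to the two fronts at time $T$. The angles tend to zero uniformly, because $\sigma_T$ passes within $\delta$ of $\pi v$ and of $\pi v'$. So the $C^1$ map $\sigma_T$ has Jacobian $(1+o(1))e^{L_T}$. It is injective, since a geodesic enters and leaves a convex set at most once. Consequently, for every $A$,
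$$(\sigma_T)_*\big(dv\,dv'|_{\{L_T\ge-A\}}\big)\le2e^A\lambda. \tag{5}$$

### 5.2. A subexponential bound

We claim that $L_T=o(T)$ when $v$ and $v'$ are good.

By (2), $\log J(y_T,x_T)$ equals the integral of $\psi$ over the segment from $y_T$ to $x_T$, up to $O(\log T)$. This segment has length $2T+O(1)$. By Lemma 7, one half of it follows $g^tv$ and the other follows $-g^tv'$, with errors that tend to zero as $t\to\infty$, uniformly in $T$.

The function $\psi$ is bounded, and uniformly continuous near compact sets. So property 2 gives
$$\log J(y_T,x_T)=\int_0^T\psi(g^tv)\,dt+\int_0^T\psi(-g^tv')\,dt+o(T).$$
By (2) and the symmetry of $J$, the last integral equals $\int_0^T\psi(g^tv')\,dt+O(\log T)$. The claim now follows from (2).

### 5.3. Spliced geodesics are not exceptional

Fix a rational $a>0$ and put $r=e^{-aT}$. Let $E_T(v,v')$ be the integral of $D_r$ over the segment $[y_T,x_T]$.

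All geodesics of $\mathcal W$ cross a fixed ball of $X$, and this ball covers each point of $M$ boundedly many times. So (5), the invariance of $m$ and Lemma 4 give
$$\int_{\{L_T\ge-aT/8\}}E_T\,dv\,dv'\le Ce^{aT/8}\,T\int_{SM}D_r\,dm\le CTe^{-aT/8}.$$

By section 5.2, almost every pair belongs to the domain of integration for all large $T$. By the Borel–Cantelli lemma, $E_T$ decays exponentially for almost every pair. The same argument applies to the integral of $D_{e^{-aT}}$ over $[y_{T+1},x_{T+1}]$.

### 5.4. The sequence $L_T$ converges

Take a pair of good vectors for which the conclusions of section 5.3 hold for all rational $a>0$. Let $\tilde x$ and $\tilde y$ be the points of $[y_{T+1},x_{T+1}]$ at distance $1$ from $x_{T+1}$ and $y_{T+1}$ respectively.

Choose $a$ small and put $r=e^{-aT}$. By Lemma 7, for large $T$ the two ends of the segment $[y_{T+1},x_{T+1}]$ stay within $r^2/10$ of $\gamma_v$ and $\gamma_{v'}$ during the times $[T/2,T+1]$. In particular $\tilde x$ and $\tilde y$ are that close to $x_T$ and $y_T$. By convexity, the segments $[\tilde y,\tilde x]$ and $[y_T,x_T]$ are $r^2$-close.

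In each application of Lemma 5 below, $\theta$ is exponentially small in $T$, by property 3 and section 5.3.

By Lemma 5(a), the difference $\log J(\tilde y,\tilde x)-\log J(y_T,x_T)$ is exponentially small. The difference between the lengths of the two segments contributes only $O(r^2)$.

By the symmetry of $J$,
$$\log\frac{J(y_{T+1},x_{T+1})}{J(\tilde y,\tilde x)}=\log\frac{J(\tilde y,x_{T+1})}{J(\tilde y,\tilde x)}+\log\frac{J(x_{T+1},y_{T+1})}{J(x_{T+1},\tilde y)}.$$
The first term on the right is the integral over $[\tilde x,x_{T+1}]$ of the trace of a nonnegative solution of (1). We compare it with
$$\log J_\Sigma(v,T+1)-\log J_\Sigma(v,T)=\int_T^{T+1}\operatorname{tr}U_1(t)\,dt,$$
where $U_1$ is the shape operator of the front along $\gamma_v$.

Apply Lemma 5(b) on $[T/2,T+1]$. Since $U_1\ge0$, the solutions of $Y'=U_1Y$ are Jacobi fields of nondecreasing norm. By Lemma 6 and property 1, $\|Y(T/2)Y(t)^{-1}\|$ is exponentially small for $t\in[T,T+1]$. So the two integrals differ by an exponentially small amount.

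The second term on the right is compared in the same way with the increment of $\log J_{\Sigma'}(v',\cdot)$.

Therefore $L_{T+1}-L_T$ decays exponentially, and $L_T$ has a finite limit for almost every pair.

### 5.5. Conclusion

The sets $Z_A=\{\inf_TL_T\ge-A\}$ exhaust $\Sigma\times\Sigma'$ up to a null set. By (5), the image of $dv\,dv'|_{Z_A}$ under $\sigma_T$ is at most $2e^A\lambda$ for all large $T$. Since $\sigma_T\to\sigma$ pointwise, the same bound holds for its image under $\sigma$. This proves Proposition 8. ∎

## 6. Only $m$ satisfies the entropy formula

In this section we prove Theorem 2. The manifold is closed, the flow is a $C^1$ Anosov flow, and $m$ is normalized.

### 6.1. Tame measures

Fix a small $\rho>0$. Let $B_T(v)$ be the set of $w$ with $d(g^tv,g^tw)\le\rho$ for $|t|\le T$. Let $B_T^+(v)$ and $B_T^-(v)$ be the one-sided versions. For each small radius we have, uniformly in $v$ and in the sphere or local unstable leaf $\Sigma$,
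$$\begin{aligned}
\operatorname{Leb}_\Sigma\big(B_T^+(v)\big)&\le\exp\Big(-\int_0^T\psi(g^tv)\,dt+o(T)\Big),\\
m\big(B_T(v)\big)&=\exp\Big(-\int_{-T}^T\psi(g^tv)\,dt+o(T)\Big).
\end{aligned} \tag{6}$$

Indeed, orbits in such a ball are exponentially close to each other away from the ends of the time interval, up to a small time shift. So the integrals of $\psi$ along them differ by $o(T)$. The first estimate then follows from (2). For spheres based near $\pi v$ the same argument gives the reverse inequality. Integrating over the base point and using the invariance of $m$ gives the second estimate.

Call a finite measure $\kappa$ on $SM$ *$\varepsilon$-tame* if, for all $v$ and $T$,
$$\kappa(B_T(v))\le C\exp\Big(-\int_{-T}^T\psi(g^tv)\,dt+\varepsilon T\Big).$$

**Lemma 9.** *For every $a>0$ there is $\varepsilon>0$ such that every $\varepsilon$-tame measure $\kappa$ satisfies*
$$\int D_{e^{-aT}}\circ g^t\,d\kappa\le C_\kappa e^{-aT/8}\qquad\text{for large }T\text{ and }|t|\le2T.$$

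*Proof.* Put $\Delta_s=D[\mathcal R_{s/2}-\mathcal R_s]$. This function is $C/s$-Lipschitz, and $\int\Delta_s\,dm\le Cs^{1/4}$. Moreover, $D_r\le\sum_{j\ge0}\Delta_{2^{-j}r}$.

Let $s\le e^{-aT}$ and $S=b\log(1/s)$, where $b$ is large in terms of $a$. If $w,w'\in B_S(v)$ and $|t|\le2T$, then $g^tw$ is $s^2$-close to $g^{t'}w'$ for some $t'$ with $|t'-t|\le1$. Hence
$$\Delta_s(g^tw)\le\Delta_s(g^{t-1}w')+\Delta_s(g^{t+1}w')+Cs.$$

Cover $SM$ by balls $B_S(v_i)$ such that the concentric balls of radius $\rho/2$ are disjoint. In each ball, integrate the inequality in $w$ against $\kappa$, and average it in $w'$ over the smaller ball against $m$. By (6) and tameness,
$$\int\Delta_s\circ g^t\,d\kappa\le Ce^{2\varepsilon S}s^{1/4}.$$
This is at most $Cs^{1/8}$ if $\varepsilon<1/(16b)$. Sum over $s=2^{-j}e^{-aT}$. ∎

### 6.2. Proof of Theorem 2

We use the Brin–Katok theorem [BK], including its two-sided form [Yo]. For an ergodic $\mu$ and $\mu$-almost every $v$, it gives
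$$\mu(B_T^-(v))=e^{-Th(\mu)+o(T)},\qquad\mu(B_T(v))=e^{-2Th(\mu)+o(T)}.$$
For an Anosov flow this holds for each small fixed radius. With (6) and Theorem 1, it shows that $h(m)=\int\psi\,dm$.

Ruelle's inequality $h(\mu)\le\int\psi\,d\mu$ holds in class $C^1$. So, for uniqueness, it suffices to consider an ergodic $\mu$ with $h(\mu)=\int\psi\,d\mu$. Denote by $W(v)$ the local strong unstable leaf of $v$ of radius $\rho$, and by $\operatorname{Leb}_v$ its Lebesgue measure.

**Step 1: tameness.** Fix $\varepsilon>0$. Up to a $\mu$-null set, $SM$ is a countable union of sets $Z$ on which the Brin–Katok limits for the radius $C\rho$ and the Birkhoff limits for $\psi$ are uniform. Since $h(\mu)=\int\psi\,d\mu$, the measure $\mu|_Z$ is $\varepsilon$-tame.

The measure $\kappa_Z=\int_Z\operatorname{Leb}_v\,d\mu(v)$ is $\varepsilon$-tame too. Indeed, the vectors $v\in Z$ for which $W(v)$ meets $B_T(w)$ lie in a backward ball of radius $C\rho$ around any one of them. So their $\mu$-measure is at most $\exp(-\int_{-T}^0\psi(g^tw)\,dt+o(T))$. For each of them, the first estimate in (6) bounds $\operatorname{Leb}_v(B_T(w))$.

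Lemma 9 and the Borel–Cantelli lemma now give the following. For $\mu$-almost every $v$ and every rational $a>0$, the quantities
$$\int_{-2T}^{2T}D_{e^{-aT}}(g^tv)\,dt\quad\text{and}\quad\int_{W(v)}\int_{-2T}^{2T}D_{e^{-aT}}(g^tw)\,dt\,d\operatorname{Leb}_v(w) \tag{7}$$
decay exponentially in $T$.

**Step 2: typical leaves lie in the basin of $m$.** By (7), almost every vector of $W(v)$ is good. Apply Proposition 8 with $\Sigma$ a small piece of $W(v)$ and $\Sigma'$ a piece of a typical sphere.

By Theorem 1, $\lambda$-almost every geodesic lies in the basin of $m$. Hence so does almost every spliced geodesic. Membership in the basin depends only on the forward endpoint. So, for $\mu$-almost every $v$, the basin of $m$ has full measure in $W(v)$.

**Step 3: the densities.** For $w\in W(v)$ put
$$e_j(v,w)=\int_{-j-1}^{-j}\big(\psi(g^tv)-\psi(g^tw)\big)\,dt,\qquad\varrho_k=\exp\sum_{j=0}^{k-1}e_j.$$
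Apply Lemma 5(b) on $[-2j,-j]$, with $r=e^{-aj}$ and $a$ small. By (7), the norm of $e_j(v,\cdot)$ in $L^1(\operatorname{Leb}_v)$ decays exponentially.

On the other hand, $\varrho_k=e^{o(k)}$ uniformly, since $\psi$ is continuous. Therefore $\varrho_k(v,\cdot)$ converges, both almost everywhere and in $L^1$, to a positive function $\varrho(v,\cdot)$.

**Step 4: the conditional measures.** We now follow the convexity argument of Ledrappier [LY, §6.1]. Choose $s>0$ such that $f=g^s$ is ergodic for $\mu$.

There is a measurable partition $\zeta$ with the following properties. For almost every $v$, the atom $\zeta(v)$ lies in $W(v)$ and contains a neighborhood of $v$ in that leaf. The partitions $f^{-k}\zeta$ increase to the partition into points, and $H_\mu(f^{-1}\zeta\mid\zeta)=s\,h(\mu)$. See [LS] and [OP]. For an Anosov flow this uses only the expansion of the strong unstable leaves and the nonexpansion of the weak stable ones, and no distortion estimate.

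Let $\hat\mu_v$ be the probability measure $\varrho(v,\cdot)\operatorname{Leb}_v/N(v)$ on $\zeta(v)$. By Step 3, the normalizing constant $N(v)$ is positive and finite. The measure $\hat\mu_v$ depends only on the atom. A change of variables gives
$$q(v):=\hat\mu_v\big((f^{-1}\zeta)(v)\big)=\frac{N(fv)}{N(v)}\exp\Big(-\int_0^s\psi(g^tv)\,dt\Big).$$

Since $q\le1$, the coboundary $\log N\circ f-\log N$ is bounded above, so its integral is zero. Thus
$$-\int\log q\,d\mu=s\int\psi\,d\mu=H_\mu(f^{-1}\zeta\mid\zeta).$$
This is the case of equality in Jensen's inequality. Hence $\hat\mu_v$ agrees with the conditional measure of $\mu$ on the atoms of $f^{-1}\zeta$. The same argument applies to $f^{-k}\zeta$ for every $k$, so the two measures coincide.

Thus the conditional measures of $\mu$ are absolutely continuous with respect to $\operatorname{Leb}_v$. By Step 2, $\mu$-almost every vector lies in the basin of $m$. So $\mu=m$.

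**Step 5: arbitrary fronts.** Let $\Sigma$ be any sphere or local unstable leaf. Let $\mathcal C$ be a closed set of probability measures that does not contain $m$. The first estimate in (6) gives the standard large deviation bound (see [Ki]): the vectors of $\Sigma$ whose empirical measure at time $T$ lies in $\mathcal C$ have measure at most
$$\exp\Big(T\sup\Big\{h(\mu)-\int\psi\,d\mu:\ \mu\in\mathcal C\text{ invariant}\Big\}+o(T)\Big).$$
Entropy is upper semicontinuous for an Anosov flow, so the supremum is negative by the uniqueness just proved. The Borel–Cantelli lemma, applied to the complements of a countable base of neighborhoods of $m$, completes the proof. ∎

## 7. Proofs of the two technical lemmas

*Proof of Lemma 4.* Let $p_r(x,y)=c_nr^{-n}(1-d(x,y)/r)_+$, where $c_n$ makes this kernel have integral $1$ in Euclidean space. On $X$ its integral is $1+O(r^2)$. For a tensor field $H$ on $X$ put
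$$H_r(x)=\int_Xp_r(x,y)\,\Pi_{xy}H(y)\,dy.$$
This operator is self-adjoint and commutes with isometries. So $\mathcal R_r$ descends to $M$. It is bounded and $C/r$-Lipschitz, and it converges locally uniformly to $\mathcal R$.

Put $k=\mathcal R-\mathcal R_r$ and $\ell=r^{1/3}$. Let $A(v)$ be the average of $\Pi_{\gamma_v(0)\gamma_v(t)}k(\gamma_v(t))$ over $0\le t\le\ell$. Expand $|A|^2$ as a double integral, use the invariance of $m$, and pass from polar coordinates to the volume of $X$. With $d=d(x,y)$, we get
$$\int_{SM}|A|^2\,dm=2\int_M\int_X\big\langle\Pi_{yx}k(x),k(y)\big\rangle\,\frac{(\ell-d)_+}{\ell^2J(x,y)}\,dy\,dx.$$

Replacing $J$ by $d^{n-1}$ changes the inner integral by $O(\ell^2)$. For fixed $x$ put
$$H(y)=\ell^{-2}(\ell-d)_+\,d^{1-n}\,\Pi_{yx}k(x).$$
By self-adjointness, the new inner integral is
$$\int_X\langle H,\mathcal R-\mathcal R_r\rangle\,dy=\int_X\langle H-H_r,\mathcal R\rangle\,dy.$$

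The integral of $|H|+|H_r|$ over $\{d\le3r\}$ is $O(r/\ell)$. For $3r<d\le2\ell$ we have $|H-H_r|\le Cr\ell^{-1}d^{-n}$. This is the oscillation of the scalar factor on a ball of radius $r$; the errors due to holonomy and to the mass of $p_r$ are smaller. For $d>2\ell$ both fields vanish.

Hence the original inner integral is $O(\ell^2+(r/\ell)\log(1/r))=O(r^{1/2})$, uniformly in $x$. Since $M$ has finite volume, $\int|A|\,dm\le Cr^{1/4}$.

Finally, cutting $[-2,2]$ into intervals of length $\ell$ gives
$$D_r(v)\le C\ell+\ell\sum_{|j\ell|\le2}|A(g^{j\ell}v)|.$$
Integrate, using the invariance of $m$. ∎

*Proof of Lemma 5.* The velocities of the two geodesics are $O(r^2)$-close, and the ruled strip between them has area $O(Tr^2)$. So there are parallel orthonormal frames along them, with the velocities as first vectors, that stay $O(Tr^2)$-close under $\Pi$. Let $R_1(t)$ and $R_2(t)$ be the curvature matrices in these frames, and put
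$$Q(t)=\int_0^t(R_1-R_2).$$

If $\mathcal R$ is replaced by $\mathcal R_r$, the two matrices differ by $O(r+Tr^2)$. On each interval of length at most $1$, the error made by this replacement is bounded by a constant times the values of $D_r$ at any time within distance $1$ of that interval. Summing, we obtain $|Q|\le C\theta$. Also $|Q(t)|\le Ct$.

For solutions $U_1,U_2$ of (1), put $W=U_1-U_2+Q$. Then
$$W'=-U_1W-WU_2+U_1Q+QU_2.$$
When $U_1,U_2\ge0$, the homogeneous part of this equation acts by a left and a right factor, both of norm at most $1$. The left factor from time $0$ to time $t$ is the transpose of $Y(0)Y(t)^{-1}$. If $U_i\le2$, Duhamel's formula gives
$$|W(t)|\le C\|Y(0)Y(t)^{-1}\|+CT\theta,$$
which proves (b).

For (a), let $U_i$ be the shape operators of the spheres centered at $\gamma_i(0)$. Then $U_i=t^{-1}+O(t)$ near $0$, so $W(0+)=0$. Moreover $U_i\le1+1/t$ and $|Q(t)|\le C\sqrt\theta\min(1,\sqrt t)$. Therefore
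$$|W(t)|\le C\int_0^T(1+1/s)\,|Q(s)|\,ds\le CT\sqrt\theta.$$
The difference of the two logarithms in (a) equals $\int_0^T\operatorname{tr}(W-Q)\,dt$, and the estimate follows. ∎
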